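\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
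\newcommand{\Bun}{\mathfrak{Bun}}
\newcommand{\HQ}{\mathsf{HQ}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\td}{td}

\title[The Vafa--Intriligator formula in all genera]{The Vafa--Intriligator formula for quotients of linear spaces in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all tautological integrals on the spaces of quasimaps from a fixed curve of any genus to a quotient $V\git G$, where $V$ is any representation of a connected reductive group without strictly semistable points. The answer is a finite sum of residues at solutions of the Bethe equations. When $\pi_1(G)$ is torsion free, we prove the same formula in $K$-theory. This extends the formula of Ontani, Sinha and Xu for Hyperquot schemes. The usual rule of discarding solutions with repeated entries fails in this generality, and we give the correct rule.
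\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a smooth projective complex curve $C$ of genus $g$, a connected reductive group $G$, a representation $V=V_1\oplus\dots\oplus V_n$ of $G$, and line bundles $M_1,\dots,M_n$ on $C$. Fix also a character $\theta$ of $G$ for which every semistable vector of $V$ is stable. For $d\in\pi_1(G)$, the quasimap space $Q_d$ is the moduli stack of pairs
\[
(\CP,u),\qquad u\in H^0(C,\CV),\qquad \CV\coloneqq\bigoplus_i\CP(V_i)\otimes M_i,
\]
where $\CP$ is a $G$-bundle of degree $d$ and $u$ is stable at the generic point of $C$.

If $V\git G$ is a Grassmannian, then $Q_d$ is a Quot scheme. The Vafa--Intriligator formula \cite{Ber,MO} evaluates on it every polynomial in the Chern classes of the universal bundle restricted to a point of $C$. If $V\git G$ is a partial flag variety, then $Q_d$ is a Hyperquot scheme, and the corresponding formula is the main theorem of Ontani, Sinha and Xu \cite[Theorem 1.2]{OSX}.

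In this article, we prove such a formula for every triple $(G,V,\theta)$ as above, every genus and every tautological class. The quotient may be an orbifold and may be non-compact. It need not be Fano or carry a torus action with isolated fixed points. For Hyperquot schemes, we obtain two extensions proposed in \cite{OSX}: to all K\"unneth components of the Chern classes, and to $K$-theory.

\subsection{Statement of the main formula}
Let $A=(\BC^*)^n$ act on $V_i$ through the character $a_i^{-1}$, with first Chern class $\eps_i$. All integrals are $A$-equivariant and are defined by virtual localization \cite{GP}, so they are rational functions of $\eps=(\eps_1,\dots,\eps_n)$.

Let $T\subset G$ be a maximal torus, of rank $r$, with Lie algebra $\ft$ and Weyl group $W$, and put $Y=\ft/W$. Throughout, $\rho$ runs over the weights of $V$ with multiplicity and $\alpha$ runs over all roots. For a weight $\rho$ of $V_i$ we write $m_\rho=\deg M_i$, $\eps_\rho=\eps_i$ and $a_\rho=a_i$. Each $U\in\BC[Y]$ gives a characteristic class of the universal bundle on $Q_d\times C$,
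\[
U(\CP)=U_p\otimes1+\sum_{j=1}^{2g}U^j\otimes\delta_j+U_C\otimes[p].
\]
Here $p\in C$, and the $\delta_j$ form a symplectic basis of $H^1(C)$ with $\delta_j\delta_{j+g}=[p]$.

The variable $q$ will lie in the subgroup $\check Z=\Hom(\pi_1(G),\BC^*)$ of the dual torus $\check T=\Hom(X_*(T),\BC^*)$. For $s>0$, let
\[
\check Z_s=\{q\in\check Z: |q^d|=s^{\theta(d)}\text{ for all }d\}.
\]
For $c\in\BC^*$ and a weight $\mu$, let $c^\mu\in\check T$ be the element $\lambda\mapsto c^{\mu(\lambda)}$. Given $\Phi\in\BC[Y]$, define the following functions of $x\in\ft$:
\begin{equation}\label{eq:B}
\ell_\rho=\rho(x)+\eps_\rho,\qquad \ell_\alpha=\alpha(x),\qquad
B=e^{-d\Phi}\prod_\rho\ell_\rho^{\,\rho}\prod_\alpha\ell_\alpha^{-\alpha}.
\end{equation}
The last product is the sign $\prod_{\alpha>0}(-1)^\alpha$. Thus $B$ is a holomorphic $W$-equivariant map from $\{\prod_\rho\ell_\rho\ne0\}$ to $\check T$. The \emph{Bethe equation} is $B(x)=q$.

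\begin{definition}\label{def:vacuum}
Let $q\in\check Z$, and let $x$ be a solution of $B(x)=q$ with image $y\in Y$. The branch of $\log(B/q)$ vanishing at $x$ is a closed $1$-form invariant under the stabilizer of $x$ in $W$. It is therefore the pullback of $d\CW$, for a holomorphic function $\CW$ defined near $y$. We call $y$ a \emph{vacuum} if it is a critical point of $\CW$ \emph{on $Y$}. The contribution of an isolated vacuum is the Grothendieck residue
\[
\Cont_y(U)=\Res_y\frac{U\,\Theta\,\det(\partial_i\partial_j\CW)^g\,dy_1\cdots dy_r}{\partial_1\CW\cdots\partial_r\CW},
\qquad
\Theta=\left(\frac{\det(\partial y/\partial x)^2}{\prod_\alpha\ell_\alpha}\right)^{g-1}\prod_\rho\ell_\rho^{\,g-1-m_\rho}.
\]
Here the $y_i$ are local coordinates on $Y$, $\partial_i=\partial/\partial y_i$, and the $x_i$ are a basis of the weight lattice. The function $\Theta$ is a holomorphic unit near $y$.
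\end{definition}

Away from the walls $\ell_\alpha=0$, every solution is a vacuum. If it is also a simple solution, then its contribution has the familiar form
\begin{equation}\label{eq:simple}
\Cont_y(U)=U\prod_\rho\ell_\rho^{-m_\rho}\cdot J^{g-1},\qquad
J=\frac{\prod_\rho\ell_\rho}{\prod_\alpha\ell_\alpha}\det\left(\frac{\partial\log B_i}{\partial x_j}\right).
\end{equation}

For $x\in\ft$, let $V^x\subset V$ be the sum of the weight spaces with $\ell_\rho(x)=0$. We call $\eps$ \emph{admissible} if, for every $x$, the weights of $V^x$ lie in an open half-space. The admissible parameters form the complement of finitely many proper linear subspaces. If the weights of $V$ lie in an open half-space, as they do for flag varieties, then every $\eps$ is admissible, including $\eps=0$. Let $\Sigma\subset Y$ be the image of the set of $x$ such that $V^x$ contains a semistable vector. This set is finite, because the weights of a stable vector span $\ft^*$.

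\begin{theorem}\label{thm:main}
Let $\eps$ be admissible, let $\Phi,U\in\BC[Y]$, and let $\Omega\subset Y$ be a relatively compact open neighbourhood of $\Sigma$. For all sufficiently small $s$ and all $q\in\check Z_s$, the set $\Omega$ contains finitely many vacua, and
\[
\sum_{d\in\pi_1(G)}q^d\int_{[Q_d]^{\vir}}U_p\,e^{\Phi_C}=\sum_{\textup{vacua }y\in\Omega}\Cont_y(U).
\]
\end{theorem}

\begin{remark}
It is part of the assertion that the integrals of $U_p\Phi_C^k$ are regular at $\eps$, that the exponential series converges for each $d$, and that the sum over $d$ converges absolutely. The same applies to the next two theorems.
\end{remark}

Now take the $y_i$ to be homogeneous generators of $\BC[Y]$, and denote their K\"unneth components $(y_i)_p,\ y_i^j,\ (y_i)_C$ by $y_i,\ b_i^j,\ f_i$. These generate the tautological ring. Let $\int db$ extract the coefficient of $\prod_{i\le r,\,j\le g}b_i^jb_i^{j+g}$ in the exterior algebra on the symbols $b_i^j$.

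\begin{theorem}\label{thm:kunneth}
In the situation of Theorem~\ref{thm:main}, for every polynomial $P(y,b)$ and all $k_1,\dots,k_r\ge0$,
\[
\sum_dq^d\int_{[Q_d]^{\vir}}P(y,b)\prod_if_i^{k_i}\,e^{\Phi_C}
=\sum_{\textup{vacua }y\in\Omega}\Res_y\ \Theta\left(\int db\;P\,e^{H}\right)\prod_i\frac{k_i!\,dy_i}{(\partial_i\CW)^{k_i+1}},
\]
where $H=\sum_{i,i'}\partial_i\partial_{i'}\CW\sum_{j\le g}b_i^jb_{i'}^{j+g}$.
\end{theorem}

We call the above the \emph{additive} setting. In the \emph{multiplicative} setting we assume that $\pi_1(G)$ is torsion free and put $Y=T/W$. By theorems of Steinberg, $Y$ is smooth and centralizers of elements of $T$ are connected. The ring $\BC[Y]$ is spanned by characters of representations. For a representation $U$, put
\[
U_p=\CP(U)|_p,\qquad U_C=R\pi_*\bigl(\CP(U)\otimes K_C^{1/2}\bigr),
\]
where $\pi$ is the projection along $C$, and extend linearly to $\BC[Y]$. A virtual representation $E$, called the \emph{level}, gives a line bundle $\CD_E=(\det E_C)^{-1}$. Replace \eqref{eq:B} by the following functions of $z=e^x\in T$:
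\begin{equation}\label{eq:BK}
\ell_\rho=1-a_\rho z^{-\rho},\qquad\ell_\alpha=1-z^{-\alpha},\qquad
B=e^{-d\Phi}\prod_{\mu\in E}(z^\mu)^\mu\prod_\rho\ell_\rho^{\,\rho}\prod_\alpha\ell_\alpha^{-\alpha}.
\end{equation}
The last product now equals $\prod_{\alpha>0}(-z^\alpha)^\alpha$. Vacua, contributions, admissibility and $\Sigma$ are defined as before. The admissible $a\in A$ form the complement of finitely many proper closed subgroups. They include all $a$ with every $|a_i|<1$, since then the weights of $V^z$ are negative on $\log|z|$. We write $\chi(Q_d,F)$ for the equivariant Euler characteristic of $\CO^{\vir}\otimes F$, which is a rational function of $a$.

\begin{theorem}\label{thm:K}
Suppose that $\pi_1(G)$ is torsion free. Let $a$ be admissible, let $E$ be any level, let $\Phi,U\in\BC[Y]$, and let $\Omega$ be a relatively compact open neighbourhood of $\Sigma$. For all sufficiently small $s$ and all $q\in\check Z_s$, the set $\Omega$ contains finitely many vacua, and
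\[
\sum_{d\in\pi_1(G)}q^d\,\chi\bigl(Q_d,\CD_E\,U_p\,e^{\Phi_C}\bigr)=\sum_{\textup{vacua }y\in\Omega}\Cont_y(U).
\]
\end{theorem}

\subsection{Specializations}
In the Fano case there is no need to take $q$ small or to select among the vacua.

\begin{corollary}\label{cor:fano}
Suppose that the weights of $V$ lie in an open half-space and that $\theta=\det V$. For $\Phi=0$, Theorem~\ref{thm:main} holds for every $\eps$ and every $q\in\check Z$, with the sum taken over all vacua.
\end{corollary}

Next, let $\HQ_{\mathbf d}$ be the Hyperquot scheme of flags $\CE_1\subset\dots\subset\CE_k\subset\CE_{k+1}=\CO_C^{\oplus r_{k+1}}$, where $\CE_j$ has rank $r_j$ and degree $-d_j$. Put $r_0=0$. Write $z_{i,j}$ for the Chern roots of $\CE_j^\vee$ and $w_{i,j}$ for the $K$-theoretic Chern roots of $\CE_j$. For $j=k+1$ these are equivariant parameters, to which we give pairwise distinct values. A solution of either system below, in power series in $q_1,\dots,q_k$, is a \emph{flag solution} if its constant terms form a flag of subsets of sizes $r_1,\dots,r_k$ in the set of equivariant parameters. We take solutions up to reordering in $i$.

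\begin{corollary}\label{cor:HQ}
Each of the following systems has exactly one flag solution for every flag of subsets.
\begin{enumerate}
\item[(i)] In cohomology, $\sum_{\mathbf d}q^{\mathbf d}\int_{[\HQ_{\mathbf d}]^{\vir}}U_pe^{\Phi_C}$ is the sum of $UJ^{g-1}$ over the flag solutions of
\[
P_{i,j}\coloneqq\prod_b(z_{i,j}-z_{b,j+1})+(-1)^{r_j-r_{j-1}}q_j\,e^{\partial\Phi/\partial z_{i,j}}\prod_b(z_{i,j}-z_{b,j-1})=0,
\]
where $J=\det(\partial P_{i,j}/\partial z_{i',j'})\big/\prod_j\prod_{i\ne b}(z_{i,j}-z_{b,j})$.
\item[(ii)] In $K$-theory, $\sum_{\mathbf d}q^{\mathbf d}\chi(\HQ_{\mathbf d},U_p)$ is the sum of $UJ^{g-1}$ over the flag solutions of
\[
B_{i,j}\coloneqq\frac{\prod_b(1-w_{i,j}/w_{b,j+1})}{\prod_b(1-w_{b,j-1}/w_{i,j})}\prod_{b\ne i}\Bigl(-\frac{w_{b,j}}{w_{i,j}}\Bigr)=q_j,
\]
where
\[
J=\det\left(-\frac{\partial\log B_{i,j}}{\partial\log w_{i',j'}}\right)\prod_{j=1}^k\frac{\prod_{i,b}(1-w_{i,j}/w_{b,j+1})}{\prod_{i\ne b}(1-w_{i,j}/w_{b,j})}.
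\]
\end{enumerate}
\end{corollary}

The case $\Phi=0$ of (i) is \cite[Theorem 4.7]{OSX}, from which the main theorem of that paper is deduced. That theorem sums over the solutions without repeated entries, which are the solutions off the walls. This rule does not extend to all smooth Fano quotients.

\begin{proposition}\label{prop:kronecker}
Let $V=\Hom(\BC^2,\BC^3)^{\oplus3}$, $G=(GL_2\times GL_3)/\BC^*$ and $\theta=\det V$. Take $\eps=0$, $\Phi=0$ and trivial $M_i$. For every $q$, the formula of Corollary~\ref{cor:fano} becomes false for $g=1$ and $U=1$ if the sum is restricted to solutions off the walls.
\end{proposition}

\subsection{Related work and future directions}
Sums of the form \eqref{eq:simple} over solutions off the walls are predicted by supersymmetric gauge theory \cite{NS,BZ,CK}. In genus zero, such formulas were proved for toric targets by Szenes and Vergne \cite{SV}. Ontani \cite{On} proved one for the classes $U_p$ in genus zero, when the action on the semistable locus is free and $V\git T$ is proper and semi-positive. In higher genus, the proofs in \cite{MO,OSX} use a torus action whose fixed loci are products of symmetric powers of $C$. On Quot schemes, integrals involving $b$- and $f$-classes were computed in \cite{MO}, and Rasul \cite{Ra} recently gave a recursion that eliminates the $f$-classes. The $K$-theoretic formula for Quot schemes is due to Sinha and Zhang \cite{SZ}.

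Our method is closest to that of Halpern-Leistner and Fernandez Herrero \cite{HF}. They compute Euler characteristics on the stack of all pairs $(\CP,u)$ from the index theorem of Teleman and Woodward \cite{TW}. They show that these agree with Euler characteristics on a semistable locus for high powers of a line bundle, and in general they give a recursion over Levi subgroups. Propositions~\ref{prop:quant} and~\ref{prop:TW} below are variants of their results, in the form needed here. The vanishing argument follows Teleman \cite{Te1}, and the stratification adapts that of Kempf, Hesselink, Kirwan and Ness \cite{Ke,Ki}. What we add is a closed formula on $Q_d$ itself, at every level and in cohomology.

For Grassmannians, reading the Bethe equation on $\ft/W$ amounts to the classical Landau--Ginzburg description in symmetric functions. In general it is close to the Lagrangian intersections in Coulomb branches studied by Teleman \cite{Te2}. The Gaussian rule for odd classes in Theorem~\ref{thm:kunneth} is modelled on \cite[Theorem 2.18]{TW}.

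The hypothesis on $\pi_1(G)$ in Theorem~\ref{thm:K} is inherited from \cite{TW}. It holds for products of general linear groups. We remove it only in cohomology.

\begin{problem}
Extend Theorem~\ref{thm:K} to groups with torsion in $\pi_1(G)$, for which $T/W$ can be singular.
\end{problem}

\subsection{Sketch of proof}
We start in $K$-theory at one large level. There the sum over \emph{all} vacua computes Euler characteristics on the stack of \emph{all} pairs. We then twist by $\theta_p^N$ and let $N$ grow. The unstable pairs stop contributing (Section~\ref{sec:strata}), and the vacua that escape to infinity as $s\to0$ become negligible (Section~\ref{sec:equations}). Liouville's theorem carries the resulting identity back to $N=0$. Applied to empty quotients, this identity shows by induction that the bounded vacua converge to $\Sigma$. Both sides then depend only on germs along $\Sigma$. This lets us change the level (Section~\ref{sec:K}) and cancel the Todd class (Section~\ref{sec:coh}).

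\section{Virtual classes and torus action}\label{sec:virtual}

\subsection{Obstruction theory}
Let $\Bun_d$ be the stack of $G$-bundles of degree $d$ on $C$. All pairs $(\CP,u)$ of degree $d$ form the quasi-smooth derived stack
\[
\fM_d=\operatorname{Spec}\Sym\bigl((R\pi_*\CV)^\vee\bigr)\longrightarrow\Bun_d,
\]
in which $Q_d$ is open. We use the following standard facts; see \cite[Section 7]{CKM} and \cite{CCK,HF}. The stack $Q_d$ is Deligne--Mumford, separated and of finite type. Its virtual tangent bundle is $T^{\vir}=R\pi_*\CV-R\pi_*\CP(\fg)$, and its derived structure sheaf represents $\CO^{\vir}$. Homogeneous generators of $\BC[V]^G$ define a proper $A$-equivariant map from $Q_d$ to a vector space contracted by $A$.

It follows that the fixed stack of $A$ is proper. It also follows that, for an equivariant perfect complex $F$, the character of $R\Gamma(Q_d,F)$ converges for $0<|a_i|<1$ to the rational function $\chi(Q_d,F)$.

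\subsection{Fixed loci}
We work in the multiplicative setting. Call $a\in A$ \emph{generic} if it generates a Zariski dense subgroup. Choose a finite cover of $A$ that acts trivially on the fixed stack, and lift $a$ to it. Let $Z$ run over the connected components of the inertia stack of the fixed stack. The lift of $a$, composed with the tautological automorphism, acts on equivariant complexes over $Z$ and $Z\times C$. Put $\ch_ZF=\sum_cc\cdot\ch F_c$, where $F_c$ is the part with eigenvalue $c$. For generic $a$, virtual localization \cite{KS} and the virtual Kawasaki formula \cite{To} give
\begin{equation}\label{eq:RR}
\chi(Q_d,F)=\sum_Z\int_{[Z]^{\vir}}\frac{\ch_Z(F)\,\Td(T_Z^{\vir})}{\ch_Z\Lambda_{-1}(N_Z^{\vir})^\vee}.
\end{equation}
Here $T_Z^{\vir}$ is the part of $T^{\vir}|_Z$ with eigenvalue $1$, and $N_Z^{\vir}$ is the rest.

For a virtual representation $E$, define a germ along $\Sigma$ by
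\[
\Phi^E=-\tfrac12\sum_{\mu\in E}(\log z^\mu)^2,
\]
using any branch of the logarithm near the finitely many values that the $z^\mu$ take over $\Sigma$. Then $e^{-d\Phi^E}=\prod_{\mu\in E}(z^\mu)^\mu$.

\begin{lemma}\label{lem:germs}
Let $a$ be generic, and put $\sX_d(E,\Phi,U)=\chi(Q_d,\CD_EU_pe^{\Phi_C})$.
\begin{enumerate}
\item[(i)] $\sX_d$ is an entire function of finite jets of $\Phi$ and $U$ along $\Sigma$. In particular it is defined for holomorphic germs.
\item[(ii)] $\sX_d(E+E',\Phi,U)=\sX_d(E,\Phi+\Phi^{E'},U)$.
\item[(iii)] For every $F$, the series $\sum_{N\ge0}w^N\chi(Q_d,F\theta_p^N)$ is a rational function of $w$ that vanishes at infinity.
\end{enumerate}
\end{lemma}
\begin{proof}
The automorphism of $\CP$ over $Z\times C$ has a constant semisimple conjugacy class $y_Z\in Y$. Together with $a$, it fixes the section $u$. Evaluating at a point where $u$ is stable shows that $y_Z\in\Sigma$. The class $\ch_Z\CP(U)$ is the Taylor series of $U$ at $y_Z$ evaluated on nilpotent Chern roots. By Grothendieck--Riemann--Roch, $\ch_ZU_C=\int_C\ch_Z\CP(U)$. So (i) follows from \eqref{eq:RR}.

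If $F_c$ are the eigenbundles of $\CP(E')$, then
\[
\ch_Z(\Phi^{E'})_C=-\sum_c\Bigl(\log c\cdot\deg F_c+\int_C\ch_2F_c\Bigr).
\]
The exponential of this class is $\ch_Z\CD_{E'}$, which proves (ii). Finally, \eqref{eq:RR} shows that $\chi(Q_d,F\theta_p^N)$ is a sum of polynomials in $N$ multiplied by $\theta(y_Z)^N$. Since $\theta(y_Z)\ne0$, this proves (iii).
\end{proof}

\section{Unstable strata}\label{sec:strata}
Fix a faithful representation $E_0$ of $G$. Our large level is $E_*=V\oplus E_0$, with trivial $A$-action, and we write $\CD=\CD_{E_*}$. On $\ft_\BR=X_*(T)\otimes\BR$, put
\[
h_0=\sum_{\mu\in E_0}\mu\otimes\mu+\sum_{\alpha>0}\alpha\otimes\alpha,\qquad
\kappa(\lambda)=\tfrac12h_0(\lambda,\lambda)+\tfrac12\sum_\rho\max(\rho(\lambda),0)^2.
\]
The form $h_0$ is positive definite. The function $\kappa$ is $W$-invariant, strictly convex and of class $C^1$. The goal of this section is the following result.

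\begin{proposition}\label{prop:quant}
Fix $d$, and let $F$ be a tensor product of complexes $U_p$ and $U_C$ attached to representations of $G$. For $N\gg0$, the restriction map
\[
R\Gamma(\fM_d,\CD F\theta_p^N)\longrightarrow R\Gamma(Q_d,\CD F\theta_p^N)
\]
is an isomorphism in every $A$-weight.
\end{proposition}

\subsection{Strata in $V$}
We repeat the construction of \cite{Ke,Ki} with $\kappa$ in place of a quadratic form. The function $\kappa$ is chosen to match the weight \eqref{eq:weight} below.

For a rational cocharacter $\lambda$ of $G$, let $P_\lambda\supset L_\lambda$ be the associated parabolic and Levi subgroups. Let $V_\lambda^+\supset V_\lambda^0$ be the subspaces on which $\lambda$ has nonnegative weights and weight zero, and write $v\mapsto v_0$ for the projection $V_\lambda^+\to V_\lambda^0$. Extend $\varphi=\theta+\kappa$ to all rational cocharacters by conjugation.

Call $\lambda$ \emph{optimal} for $v$ if it minimizes $\varphi$ subject to $v\in V_\lambda^+$. Up to conjugacy, we are minimizing a strictly convex, rational, piecewise quadratic function on finitely many rational polyhedral cones. So optimal cocharacters exist and form finitely many conjugacy classes, which we call \emph{types} and represent in $\ft_\BR$. By the Hilbert--Mumford criterion, $v$ is semistable exactly when its type is $0$. Every other type has $\varphi(\lambda)<0$, and hence $\theta(\lambda)<0$. Order the types by decreasing value of $\varphi$, breaking ties arbitrarily.

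The derivative $\theta_\lambda=\theta+d\kappa_\lambda$ of $\varphi$ at $\lambda$ is a rational character of $L_\lambda$. Strict convexity on the segment from $s_\alpha\lambda$ to $\lambda$ gives
\begin{equation}\label{eq:dominant}
\theta_\lambda(\alpha^\vee)>0\qquad\text{whenever }\alpha(\lambda)>0.
\end{equation}
Let $V_\lambda^{\circ}\subset V_\lambda^+$ be the set of vectors for which $\lambda$ is optimal.

\begin{lemma}\label{lem:KN}
A vector $v\in V_\lambda^+$ lies in $V_\lambda^\circ$ if and only if $v_0$ is $\theta_\lambda$-semistable for $L_\lambda$. The vectors of type at most $\lambda$ form an open subset of $V$. The map from $G\times_{P_\lambda}V_\lambda^\circ$ to this subset is a closed immersion, and its image is the set of vectors of type $\lambda$.
\end{lemma}
\begin{proof}
Two parabolic subgroups share a maximal torus. So we can conjugate any two cocharacters $\lambda,\lambda'$ into one torus by elements of $P_\lambda$ and $P_{\lambda'}$, and this preserves $V^+_\lambda$, $V^+_{\lambda'}$ and $\varphi$. If both are optimal for $v$, strict convexity then gives $P_\lambda=P_{\lambda'}$, and $\lambda,\lambda'$ are conjugate.

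The same remark shows that $\lambda$ is optimal for $v$ if and only if, for every $\gamma\in P_\lambda$, it minimizes $\varphi$ on the cone $\{\lambda'\in\ft_\BR:\gamma v\in V^+_{\lambda'}\}$. By convexity, this says that $\theta_\lambda$ lies in the cone spanned by the weights of $(\gamma v)_0$ for every $\gamma$. That is the Hilbert--Mumford criterion for $v_0$.

The map $G\times_{P_\lambda}V_\lambda^+\to V$ is proper. A vector of $V_\lambda^+\setminus V^\circ_\lambda$ has a type with a strictly smaller value of $\varphi$. These two facts give the openness, and they show that the map in the lemma is proper. It is injective because the optimal parabolic is unique.

It remains to show that the map is unramified, that is, that $\xi\mapsto\xi v$ is an injection $\fg/\fp_\lambda\to V/V_\lambda^+$ for $v\in V_\lambda^\circ$. Otherwise, taking the component of lowest weight gives a nonzero $\xi$ of negative $\lambda$-weight with $\xi v_0=0$. Then $\exp\xi$ fixes $v_0\in V^\circ_\lambda$, so it normalizes $P_\lambda$ and lies in $P_\lambda$. This is impossible.
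\end{proof}

\subsection{Strata in $\fM_d$}
The strata of $V$ are $A$-invariant, so a pair $(\CP,u)$ has a type at the generic point of $C$. If this type is $\lambda\ne0$, then Lemma~\ref{lem:KN} gives a reduction of $\CP$ to $P_\lambda$ at the generic point, which extends uniquely over $C$. Let $\beta$ be the degree of $\theta_\lambda$ on this reduction.

Let $\fS_{\lambda,\beta}$ be the classical stack of $P_\lambda$-bundles with invariants $d$ and $\beta$, together with a section of the subbundle $\CV^+\subset\CV$ with fibre $V_\lambda^+$ that lies generically in $V^\circ_\lambda$. Order the pairs $(\lambda,\beta)$ lexicographically.

\begin{lemma}\label{lem:strata}
For each $\lambda\neq0$, the values of $\beta$ that occur are bounded below. The union of $Q_d$ and the strata up to $(\lambda,\beta)$ is open in $\fM_d$, and $\fS_{\lambda,\beta}$ maps to it by a closed immersion.
\end{lemma}
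\begin{proof}
The semi-invariants on $V_\lambda^0$ whose weights are multiples of $\theta_\lambda$ have finitely many $A$-homogeneous generators. One of them, of weight $k\theta_\lambda$ with $k>0$, does not vanish on $u_0$. It gives a nonzero section of a line bundle of degree $k\beta+c$, where $c$ depends only on the generator and the $M_i$. This bounds $\beta$ below.

By \eqref{eq:dominant}, the character $-\theta_\lambda$ is relatively ample on $\CP/P_\lambda\to C$. Hence sections with given $\beta$ form a bounded family, and $\fS_{\lambda,\beta}\to\fM_d$ is representable and of finite type. The pairs of type at most $\lambda$ form an open substack, in which those of type $\lambda$ are closed. In particular, the union in the lemma is locally constructible.

Consider a family over a discrete valuation ring $R$ whose generic member lies in $\fS_{\lambda,\beta}$ and whose special member has invariants $(\lambda,\beta')$. By Lemma~\ref{lem:KN}, the reduction extends over the generic point of the special fibre of $C_R$. So the flat limit of its graph is the graph of the reduction of the special member, plus vertical curves. Since $\theta_\lambda$ is negative on vertical curves, $\beta'\ge\beta$. If equality holds, then the closure of the graph is finite and birational over the normal scheme $C_R$, so the reduction extends over $C_R$.

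This proves that the union is stable under generization, and hence open. It also proves that $\fS_{\lambda,\beta}$ is proper over it. The map is injective on geometric points. It is unramified, because $\CP(\fg/\fp_\lambda)\to\CV/\CV^+$ is generically injective and therefore injective on sections. So it is a closed immersion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quant}]
We work $A$-equivariantly, in a fixed $A$-weight. The strata are well ordered. By induction and passage to limits over increasing open unions, it suffices to prove that the local cohomology of $F_N=\CD F\theta_p^N$ along each $\fS_{\lambda,\beta}$ vanishes. The bound on $N$ must be independent of the stratum and of the $A$-weight. By another passage to the limit, we may replace the stratum by its part lying over a quasi-compact open substack $\mathfrak U$ of the stack of $L_\lambda$-bundles.

Let $D$ be an effective divisor on $C$. Replacing each $M_i$ by $M_i(D)$ gives a stack $\fM_d^D$. It contains $\fM_d$ as the derived zero locus of a section of the vector bundle $\mathcal R=\pi_*(\CV(D)|_D)$. Let $\fS$ be the part over $\mathfrak U$ of the stratum $(\lambda,\beta)$ of $\fM_d^D$. It meets $\fM_d$ in the locus under consideration.

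Take $D$ so large that every $\lambda$-graded piece of $\CV(D)$ has vanishing $H^1$ over $\mathfrak U$. Then $\fS$ is smooth and quasi-compact, and $\fM_d^D$ is smooth along it. The normal bundle $\CN$ of $\fS$ has class
\[
R\pi_*\bigl((\CV/\CV^+)(D)\bigr)-R\pi_*\CP(\fg/\fp_\lambda).
\]
By the Koszul complex and the filtration by order of pole, our local cohomology has an exhaustive filtration whose graded pieces are shifts of
\begin{equation}\label{eq:pieces}
R\Gamma\bigl(\fS,\ F_N\otimes\Lambda^j\mathcal R^\vee\otimes\Sym^k\CN\otimes\det\CN\bigr).
\end{equation}

Call a point of $\fS$ \emph{split} if its bundle is induced from $L_\lambda$ and $u=u_0$. Then $\lambda$ acts on it by automorphisms. Let $e$ be the degree of the $L_\lambda$-bundle. We bound the $\lambda$-weights at such a point of the complex in \eqref{eq:pieces}. The weights of $\CN$ are negative, and those of $F$ are bounded. The line bundles $\CD$ and $\det\CN$ have weights $-\sum_{\mu\in E_*}\mu(\lambda)\mu(e)$ and
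\[
\sum_{\rho(\lambda)<0}\rho(\lambda)\bigl(\rho(e)+m_\rho+\deg D+1-g\bigr)-\sum_{\alpha(\lambda)<0}\alpha(\lambda)\bigl(\alpha(e)+1-g\bigr).
\]
The weights of $\Lambda^j\mathcal R^\vee$ are at most $-\deg D\sum_{\rho(\lambda)<0}\rho(\lambda)$. In total, every weight is at most
\begin{equation}\label{eq:weight}
N\theta(\lambda)-d\kappa_\lambda(e)+c=N\theta(\lambda)-\beta+\theta(d)+c,
\end{equation}
where $c$ is independent of $e,D,j,k$ and $N$. There are finitely many types, $\theta(\lambda)<0$, and the $\beta$ that occur in $\fM_d$ are bounded below. So \eqref{eq:weight} is negative for $N\gg0$, uniformly.

Finally, a perfect complex $F'$ on $\fS$ with negative weights at all split points has no cohomology. Indeed, contraction by an integral multiple of $\lambda$ defines a map $\gamma:[\mathbb A^1/\mathbb G_m]\times\fS\to\fS$. It is the identity over $1$ and takes split values over $0$. So the identity of $R\Gamma(\fS,F')$ factors through the cohomology of $\gamma^*F'$. The coordinate on $\mathbb A^1$ has weight $-1$, so $\gamma^*F'$ has no part of weight zero, and its direct image on $\fS$ vanishes.
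\end{proof}

\section{Equations}\label{sec:equations}
In this section we make no assumption on $\theta$. The functions $\Phi$ and $U$ may be holomorphic functions on open subsets of $Y$. The first two lemmas hold in both settings. By \emph{data} we mean $(\eps,\Phi,q)$ or $(a,\Phi,q)$, with the level fixed.

\begin{lemma}\label{lem:continuity}
Let $\Omega\subset Y$ be open and relatively compact, and let $\Phi,U$ be holomorphic near $\overline\Omega$. Suppose that the equivariant parameter is admissible and that $\partial\Omega$ contains no vacuum. Then $\Omega$ contains finitely many vacua, and the hypotheses hold for all nearby data. The sum
\[
\sZ_\Omega(\Phi,U)=\sum_{\textup{vacua }y\in\Omega}\Cont_y(U)
\]
is continuous in the data and in $U$, and is holomorphic in holomorphic families.
\end{lemma}
\begin{proof}
Suppose that solutions for a sequence of data converging to the given ones tend to a point $x$ with $V^x\ne0$. Then the sum $\sum\log|\ell_\rho|\cdot\rho$ over the weights of $V^x$ stays bounded, while all of its coefficients tend to $-\infty$. This contradicts admissibility. So being a vacuum is a closed condition on the point and the data. In particular the vacua in $\Omega$ form a compact analytic subset of an affine variety, which is finite.

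For nearby data, the vacua in $\Omega$ are the critical points of small perturbations of the functions $\CW$. By continuity of residues \cite[Section 5.1]{GH}, the sum of their contributions is an integral over the fixed cycles $\{|\partial_i\CW|=\delta\text{ for all }i\}$. The remaining claims follow.
\end{proof}

At a nondegenerate critical point of $\CW$, the contribution is independent of the coordinates $y_i$. Perturbing $\CW$ to a Morse function shows the same in general. For $g=1$, trivial $M_i$ and $U=1$, the contribution is the Milnor number of $\CW$. We call this positive integer the \emph{multiplicity} of the vacuum. Note that the vacua themselves do not depend on $C$ or on the $M_i$.

\begin{lemma}\label{lem:local}
Fix an equivariant parameter and a point $x$ of $\ft$ or $T$, with image $y\in Y$ and centralizer $G^x$. For nearby parameters, the map $B$ near $x$ equals the additive map \eqref{eq:B} for $(G^x,V^x)$ near $0$, with $\Phi$ replaced by $\Phi+\Psi$. Here the additive parameter is the displacement from the fixed one, and $\Psi$ is an invariant germ depending holomorphically on it. Vacua correspond under this identification. If $y\notin\Sigma$, then $V^x$ has no $\theta$-semistable vector for $G^x$.
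\end{lemma}
\begin{proof}
The group $G^x$ is connected. Its roots are those with $\ell_\alpha(x)=0$, and its Weyl group $W^x$ is the stabilizer of $x$. So $Y$ near $y$ is $\ft/W^x$ near $0$.

Let $\xi$ be the displacement from $x$. The ratio of the two maps is a product of expressions $\prod_\mu c_\mu(\mu(\xi))^{\pm\mu}$. In each of them, $\mu$ runs over a $W^x$-stable multiset of weights, and the $c_\mu$ are holomorphic units with $c_{w\mu}=c_\mu$. Choose primitives $\Psi_\mu$ of $\log c_\mu$ with the same symmetry. The expression is then $\exp(\pm d\sum_\mu\Psi_\mu(\mu(\xi)))$, which proves the first claims.

Let $v\in V^x$ be unstable for $G$. The element $x$ acts on $v$ as an element of $A$, or of its Lie algebra, does. So $x$ normalizes the optimal parabolic of $v$, and lies in it or in its Lie algebra. Being semisimple, $x$ then commutes with an optimal cocharacter. This cocharacter destabilizes $v$ for $G^x$.
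\end{proof}

\begin{lemma}\label{lem:far}
Consider the multiplicative Bethe equation at level $E_*$, with $\Phi=0$ and all $|a_i|\le\frac12$.
\begin{enumerate}
\item[(i)] If $q$ stays in a compact subset of $\check Z$, the solutions stay in a compact subset of $T$. This holds uniformly in $a$, and the $a_i$ may vanish.
\item[(ii)] Fix $a$ with all $a_i\ne0$. Let $z_j$ be solutions for $q_j\in\check Z_{s_j}$, where $s_j\to0$. If $z_j$ leaves every compact subset of $T$, then $z_j^\theta\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\xi=\log|z|\in\ft_\BR$. Taking absolute values in the Bethe equation gives
\begin{equation}\label{eq:abs}
\log|q|=h_0(\xi,\cdot)+\sum_\rho\log|z^\rho-a_\rho|\cdot\rho.
\end{equation}
We have $|z^\rho-a_\rho|\ge\frac12$ if $\rho(\xi)\ge0$, and $|z^\rho-a_\rho|\le2$ if $\rho(\xi)\le0$. Evaluating \eqref{eq:abs} on $\xi$ therefore gives $\langle\log|q|,\xi\rangle\ge h_0(\xi,\xi)-c|\xi|$ for a constant $c$. This proves (i).

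For (ii), pass to a subsequence along which each $|\rho(\xi_j)|$ is bounded or tends to infinity. Let $K\subset\ft_\BR$ be the common kernel of the weights of the first kind, and let $\xi_j'$ be the orthogonal projection of $\xi_j$ to $K$. Then $\xi_j-\xi_j'$ is bounded. For weights of the second kind, $\log|z_j^\rho-a_\rho|=\max(\rho(\xi_j'),0)+O(1)$. So \eqref{eq:abs} restricts on $K$ to
\[
(\log s_j)\,\theta=d\kappa_{\xi_j'}+O(1).
\]
Evaluating on $\xi'_j$ gives $(\log s_j)\,\theta(\xi_j')\ge c|\xi_j|^2$ for large $j$, with $c>0$. In particular $\theta|_K\ne0$, and then the displayed equation gives $|\log s_j|=O(|\xi_j|)$. Since $\log s_j<0$, it follows that $\theta(\xi_j)\to-\infty$.
\end{proof}

\section{Virtual Euler characteristics}\label{sec:K}

\subsection{The sum over all vacua}
We work in the multiplicative setting, at level $E_*$. Write $z^h=\prod_{\mu\in E_*}(z^\mu)^\mu\prod_{\alpha>0}(z^\alpha)^\alpha$, where $h$ is the corresponding positive definite form, and put $\sigma=\prod_{\alpha>0}(-1)^\alpha$.

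The index theorem of Teleman and Woodward \cite[Theorem 2.15]{TW} states the following. Let $\Psi=\sum t_j\Psi_j$, with formal variables $t_j$ and $\Psi_j\in\BC[Y]$. Then
\begin{equation}\label{eq:TW}
\sum_d\chi\bigl(\Bun_d,\CD\,U_pe^{\Psi_C}\bigr)=\sum_zU(z)\left(\frac{\det(h-\operatorname{Hess}\Psi)}{\prod_\alpha(1-z^{-\alpha})}\right)^{g-1}.
\end{equation}
The sum is over the $W$-orbits of formal solutions of $\sigma z^he^{-d\Psi}=1$ whose constant terms lie off the walls. Each coefficient on the left is a finite sum. (The shifted level in \cite{TW} is our $-h$ on the cocharacter lattice.)

By Lemmas~\ref{lem:continuity} and~\ref{lem:far}(i), the sum over all vacua for $t\Phi$ has a Taylor expansion at $t=0$, computed with any sufficiently large $\Omega$. Denote its coefficients by $[t^k]\,\sZ_Y(t\Phi,U)$. They are holomorphic for $q\in\check Z$ and $|a_i|<\frac12$, since the proof of Lemma~\ref{lem:continuity} also allows $a_i=0$.

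\begin{proposition}\label{prop:TW}
The character of $R\Gamma(\fM_d,\CD\,U_p\Phi_C^k/k!)$ is the Taylor series in $a$ of the Laurent coefficient $[q^dt^k]\,\sZ_Y(t\Phi,U)$.
\end{proposition}
\begin{proof}
We first insert $q$ into \eqref{eq:TW}. Choose $\zeta$ in the connected centre of $G$ with $\zeta^h=q$. It acts on $\CD$ over $\Bun_d$ by $q^{-d}$, and it acts trivially on cohomology. So weighting the terms by $q^d$ is the same as translating $U$ and $\Psi$ by $\zeta$. After the substitution $z\mapsto\zeta^{-1}z$, the equation in \eqref{eq:TW} becomes $\sigma z^he^{-d\Psi}=q$.

Pushing forward from $\fM_d$ to $\Bun_d$ inserts the class
\[
\Sym(R\pi_*\CV)^\vee=\exp\sum_{l\ge1}\frac1l\,\psi^l(R\pi_*\CV)^\vee,
\]
where the $\psi^l$ are the Adams operations. Serre duality and Adams--Riemann--Roch give
\[
\psi^l(R\pi_*\CV)^\vee=\sum_ia_i^l\Bigl(-\frac1l(\psi^lV_i^*)_C+(\deg M_i+1-g)(\psi^lV_i^*)_p\Bigr).
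\]
These identities may be used inside our Euler characteristics. To see this, push forward first along $\Bun_d$, which gives a coherent complex on a power of $C$ by \cite[Lemma 1.5]{TW}, and apply the Lefschetz formula to permutations of the factors.

The effect is to replace $U$ by $U\prod_\rho\ell_\rho^{\,g-1-m_\rho}$ and to take $\Psi=t\Phi-\sum_\rho\operatorname{Li}_2(a_\rho z^{-\rho})$. Now $\sigma z^he^{-d\Psi}$ is the map \eqref{eq:BK}, and each summand of \eqref{eq:TW} is \eqref{eq:simple}.

It remains to check that for $a=0$ and $t=0$ the vacua are exactly the solutions off the walls. Near a solution $e^{x_0}$ we have $\CW=\frac12h(x-x_0,x-x_0)$. Suppose that the stabilizer of this solution is nontrivial. The invariant linear forms then have a nonzero common kernel, so the positive definite form $h$ is not a polynomial in them. Hence $d\CW\ne0$ on $Y$.
\end{proof}

\subsection{The sum over bounded vacua}
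Suppose that $\partial\Omega$ contains no vacuum for $q\in\check Z_s$ and all small $s$. Then $\sZ_\Omega$ is holomorphic near the union of these sets $\check Z_s$. It has an absolutely convergent Laurent expansion in $q$ there, whose coefficients do not depend on $s$. The same holds for its derivatives with respect to $\Phi$.

\begin{proposition}\label{prop:key}
Let $0<|a_i|<\frac12$ for all $i$. Assume that $a$ is generic or that $V$ has no semistable vector. Assume also that, at level $E_*$ and for $\Phi=0$, the vacua for $q\in\check Z_s$ accumulate in $Y$ only at a finite set $\Sigma'$ as $s\to0$. Then for every relatively compact open neighbourhood $\Omega$ of $\Sigma'$ and all $\Phi,U\in\BC[Y]$,
\[
\chi\bigl(Q_d,\CD\,U_p\Phi_C^k/k!\bigr)=[q^dt^k]\,\sZ_\Omega(t\Phi,U).
\]
\end{proposition}
\begin{proof}
Let $c_N$ and $c'_N$ be the left and right sides with $U$ replaced by $U\theta^N$. By Propositions~\ref{prop:quant} and~\ref{prop:TW}, for $N\gg0$ the difference $c_N-c_N'$ is the coefficient of $q^dt^k$ in the sum over the vacua outside $\Omega$.

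Fix $\delta>0$. By Lemma~\ref{lem:far}(ii), we can choose $s$ so that all these vacua, for $q\in\check Z_s$, satisfy $|z^\theta|<\delta$. The set $\check Z_s$ is compact, and locally in $q$ the contributions are integrals over compact cycles in the region $|z^\theta|<\delta$. Hence $c_N-c'_N=O(\delta^N)$. Since $\delta$ is arbitrary, the function
\[
\Gamma(w)=\sum_{N\ge0}(c_N-c_N')\,w^N
\]
is entire.

The series $\sum c_Nw^N$ is a rational function vanishing at infinity. This holds by Lemma~\ref{lem:germs}(iii), or because $Q_d$ is empty. On the other hand, for small $w$,
\[
\sum_{N\ge0} c_N'w^N=[q^dt^k]\,\sZ_\Omega\Bigl(t\Phi,\frac U{1-w\theta}\Bigr).
\]
The right side does not change when $\Omega$ is shrunk around $\Sigma'$. So it extends holomorphically to the complement of the finite set $\{\theta(y)^{-1}:y\in\Sigma'\}$, and it vanishes at infinity. Thus $\Gamma$ vanishes at infinity. By Liouville's theorem $\Gamma=0$, and in particular $c_0=c_0'$.
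\end{proof}

\subsection{Location of the bounded vacua}
The next result holds in both settings, and we state it in additive notation. It requires no assumption on $\theta$.

\begin{proposition}\label{prop:confine}
Let $y_j\to y$ be vacua for data $(\eps_j,\Phi_j,q_j)$. Suppose that $\eps_j$ converges to an admissible parameter $\eps$, that the $\Phi_j$ are uniformly bounded on a fixed neighbourhood of $y$, and that $q_j\in\check Z_{s_j}$ with $s_j\to0$. Then $y$ lies in the set $\Sigma$ defined by $\eps$.
\end{proposition}
\begin{proof}
Let $x$ lie over $y$. Among all counterexamples, in either setting, choose one with $\dim G^x+\dim V^x$ minimal. By Lemma~\ref{lem:local}, we may assume that the setting is additive, that $x=0$ and $\eps=0$, that the weights of $V$ lie in an open half-space, and that $V$ has no semistable vector. A vacuum for $G$ is also a vacuum for any finite cover of $G$, with the image of $q$. So we may assume that $G$ is the product of a simply connected group and a torus.

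Suppose first that a one-dimensional central torus $S$ acts trivially on $V$, and write $G=G_1\times S$. The $S$-component of the Bethe equation says that the $S$-component of $q_j$ is the exponential of a derivative of $-\Phi_j$. These derivatives are bounded, so $\theta|_S$ is trivial. Hence $V$ has no semistable vector for $G_1$. Freezing the $S$-coordinate in $\Phi_j$ at that of $y_j$ gives a smaller counterexample. So the centre of $G$ acts on $V$ with finite kernel.

We now construct a multiplicative equation with the same local model. Averaging over $W$ gives a central cocharacter $\lambda_0$ with positive weights on $V$. Refine the decomposition of $V$ so that $\lambda_0$ acts on each $V_i$ by scalars. Put $z_0=\lambda_0(1/3)$ and $a_\rho=z_0^\rho$, so that $0<a_i<\frac12$. The points $z\in T$ with $(G^z,V^z)=(G,V)$ form a finite set $\Sigma'$ containing $z_0$. By minimality, the vacua at level $E_*$ with $\Phi=0$ accumulate only at $\Sigma'$.

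Apply Proposition~\ref{prop:key} with $g=1$, trivial $M_i$, $U=1$ and $k=d=0$. The function $\sZ_\Omega$ counts vacua with multiplicity, so it is constant, and it equals $\chi(\emptyset,\CD)=0$. Hence there are no vacua near $z_0$ for small $s$. By Lemma~\ref{lem:local} at $z_0$, there is therefore an invariant germ $\Psi$ such that the additive data $(0,\Psi,q_j)$ have no vacuum in a fixed neighbourhood of $0$ for large $j$.

Let $\Omega$ be the image of a small $W$-invariant ball around $0$, and consider the data
\[
\bigl(\tau\eps_j,\ \tau\Phi_j+(1-\tau)\Psi,\ q_j\bigr),\qquad0\le\tau\le1.
\]
Every $x'\ne0$ has $(G^{x'},V^{x'})\ne(G,V)$. By minimality and compactness, for large $j$ none of these data has a vacuum on $\partial\Omega$. By Lemma~\ref{lem:continuity}, the number of vacua in $\Omega$, counted with multiplicity, is independent of $\tau$. It is zero at $\tau=0$ and positive at $\tau=1$, a contradiction.
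\end{proof}

We return to our standing assumption on $\theta$. The set $\Sigma$ is a finite union of solution sets of systems $\ell_\rho=0$ whose weights span $\ft^*$. So a neighbourhood of $\Sigma$ also contains the sets $\Sigma$ of all nearby parameters. By Proposition~\ref{prop:confine} and Lemma~\ref{lem:continuity}, in either setting the coefficient
\[
\sZ_d(\Phi,U)\coloneqq[q^d]\,\sZ_\Omega(\Phi,U)
\]
is defined for all holomorphic germs along $\Sigma$ and is independent of $\Omega\supset\Sigma$. It is holomorphic in the admissible parameter and in holomorphic families of $\Phi$. It is continuous under uniform convergence of $\Phi$ and $U$ near $\Sigma$. In particular, $\sZ_d(t\Phi,U)$ is an entire function of $t$.

\begin{proof}[Proof of Theorem~\ref{thm:K}]
We must show that $\sX_d=\sZ_d$. Take first the level $E_*$ and $\Phi,U\in\BC[Y]$. By Propositions~\ref{prop:key} and~\ref{prop:confine}, the Taylor coefficients in $t$ of the two sides for $t\Phi$ agree when $a$ is generic and $0<|a_i|<\frac12$. One side is rational in $a$, and the other is holomorphic on the connected set of admissible parameters. So they agree for all admissible $a$. Setting $t=1$ proves the theorem at level $E_*$.

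Now let $a$ be generic. By the Oka--Weil theorem, a germ along the finite set $\Sigma$ is a uniform limit of elements of $\BC[Y]$ on a neighbourhood of $\Sigma$. By Lemma~\ref{lem:germs}(i), the identity at level $E_*$ therefore holds for all germs. Replacing $(E,\Phi)$ by $(E_*,\Phi+\Phi^{E-E_*})$ does not change $\sX_d$, by Lemma~\ref{lem:germs}(ii), and it does not change $B$. Hence
\begin{equation}\label{eq:germs}
\sX_d=\sZ_d\qquad\text{for generic $a$, all levels and all germs }\Phi,U.
\end{equation}
For $\Phi,U\in\BC[Y]$, we pass to all admissible $a$ as in the first paragraph.
\end{proof}

\section{Virtual integrals}\label{sec:coh}

\subsection{Proof of Theorem~\ref{thm:main}}
We must show that $\int_{[Q_d]^{\vir}}U_pe^{\Phi_C}$ equals the additive coefficient $\sZ_d(\Phi,U)$. As in the last proof, it suffices to treat small generic $\eps$.

\subsubsection*{The torsion-free case}
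Suppose that $\pi_1(G)$ is torsion free. Put $a=e^{-\eps}$, and use the lift of $a$ close to the identity in \eqref{eq:RR}. The map $Q_d\to\Bun_d$ is representable, so a nontrivial automorphism of a quasimap acts nontrivially on $\CP$. Hence $y_Z\to1$ as $\eps\to0$ exactly when $Z$ is an untwisted sector, that is, a component of the fixed stack.

Identify $\ft/W$ near $0$ with $T/W$ near $1$. Regard $U$ and $\Phi$ as germs at the points of the multiplicative set $\Sigma$ near $1$, and extend them by zero at its other points. Comparing \eqref{eq:RR} with virtual localization in cohomology gives, for all such germs,
\begin{equation}\label{eq:todd}
\sX_d(0,\Phi,U)=\int_{[Q_d]^{\vir}}U_pe^{\Phi_C}\Td(T^{\vir}).
\end{equation}

Let $\td(w)=w/(1-e^{-w})$, and let $L$ be a primitive of $\log\td$ near $0$. With the additive $\ell_\rho$ and $\ell_\alpha$, put
\[
\Psi=\sum_\rho L(\ell_\rho)-\sum_\alpha L(\ell_\alpha),\qquad
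\Upsilon=\prod_\rho\td(\ell_\rho)^{m_\rho+1-g}\prod_\alpha\td(\ell_\alpha)^{g-1}.
\]
Grothendieck--Riemann--Roch says that $\ch_kR\pi_*(F\otimes K_C^{1/2})=\int_C\ch_{k+1}F$. This gives $\Td(T^{\vir})=\Upsilon_pe^{\Psi_C}$. By \eqref{eq:todd} and \eqref{eq:germs}, our integral is therefore the multiplicative coefficient $\sZ_d(\Phi-\Psi,U/\Upsilon)$ at level zero.

The factor $e^{d\Psi}$ turns \eqref{eq:BK} into \eqref{eq:B}, and the factor $\Upsilon^{-1}$ turns the multiplicative $\Theta$ into the additive one. So this coefficient is the additive $\sZ_d(\Phi,U)$.

\subsubsection*{The general case}
Write $G=G'/K$, where $G'$ is the product of a simply connected group and a torus, and $K$ is a finite central subgroup. Embed $K$ in a torus $S$, and put $\widetilde G=(G'\times S)/K$. Then $\pi_1(\widetilde G)$ is torsion free and surjects onto $\pi_1(G)$. The map $\widetilde G\to G_1=G\times S/K$ is an isogeny with kernel isomorphic to $K$.

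Identify $S/K$ with $(\BC^*)^l$. Let $G_1$ act on $V\oplus\BC^l$, with stability $(\theta,1,\dots,1)$. Lift $d$ to $\tilde d=(d,d')\in\pi_1(\widetilde G)\subset\pi_1(G_1)$. Twist the new summands by line bundles of degrees $-d'_i$, and give them equivariant parameter zero.

The quasimap space of degree $\tilde d$ for $G_1$ is $Q_d$. The new Bethe equations are $x_i'=q_i'$, and they multiply each contribution by $(q')^{d'}$. So the identity for $(G,d)$ is equivalent to the identity for $(G_1,\tilde d)$.

The quasimap space for $\widetilde G$ is proper and \'etale of degree $|K|^{2g-1}$ over the one for $G_1$, with the pulled back obstruction theory. On the other side, the vacua of $\widetilde G$ for $\tilde q$ are the vacua of $G_1$ for the $|K|$ preimages of $\tilde q$. The change of lattice multiplies $\Theta$ by $|K|^{2g-2}$. So both sides of the identity in degree $\tilde d$ are multiplied by $|K|^{2g-1}$, and the theorem for $\widetilde G$ implies the theorem for $G$. \qed

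\subsection{Proof of Theorem~\ref{thm:kunneth}}
Both sides are linear functionals on the free algebra $\mathbb D=\BC[y_i,f_i]\otimes\Lambda[b_i^j]$, on which $Sp_{2g}(\BC)$ acts through the index $j$. The right side is invariant, because $H$ and $\int db$ are. The integrals on the left are invariant under deformation of $(C,M_1,\dots,M_n)$. Take the $M_i$ to be powers of $\CO_C(p)$ and vary $(C,p)$. The monodromy group $Sp_{2g}(\BZ)$ is Zariski dense, so the left side is also invariant. By complete reducibility, it suffices to compare the two sides on the invariants of $\mathbb D$.

For $u\in\BC[Y]$, expanding $u(\CP)$ in K\"unneth components gives
\begin{equation}\label{eq:uC}
u_C=\sum_i\partial_iu\cdot f_i-\sum_{i,i'}\partial_i\partial_{i'}u\sum_{j\le g}b_i^jb_{i'}^{j+g}.
\end{equation}
We use this formula to regard $u_C$ as an element of $\mathbb D$. By the first fundamental theorem for the symplectic group, the invariants of $\mathbb D$ are generated by the $y_i$, the $f_i$, and the elements
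\[
\sum_{j\le g}\bigl(b_i^jb_{i'}^{j+g}+b_{i'}^jb_i^{j+g}\bigr)=y_if_{i'}+y_{i'}f_i-(y_iy_{i'})_C.
\]
So the invariants are spanned by the Taylor coefficients in $t$ of the expressions $U(y)e^{tu_C}$.

By \eqref{eq:uC}, the right side of the theorem sends $U(y)e^{tu_C}$ to the Taylor series of
\[
\sum_y\Res_y\frac{U\,\Theta\,\det\bigl(\partial_i\partial_{i'}(\CW-tu)\bigr)^g\,dy_1\cdots dy_r}{\prod_i\partial_i(\CW-tu)}.
\]
Replacing $\Phi$ by $\Phi+tu$ replaces $\CW$ by $\CW-tu$, so this is the Taylor series of $\sZ_\Omega(\Phi+tu,U)$. By Theorem~\ref{thm:main}, the left side gives the same series. \qed

\section{Explicit formulas}

\subsection{Fano quotients}
\begin{proof}[Proof of Corollary~\ref{cor:fano}]
Since $\theta=\sum\rho$, the rescaling $(x,\eps,q)\mapsto(cx,c\eps,c^\theta q)$ preserves vacua. We claim that the vacua are uniformly bounded for $q=s^\theta q'$, where $0<s\le1$ and $q'$ lies in a compact subset of $\check Z$.

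Otherwise, take vacua with $|x_j|\to\infty$ and rescale by $c=1/|x_j|$. Absorb $|q_j'|$ into a bounded linear function $\Phi_j$. We obtain vacua on the unit sphere, with parameters tending to $\eps=0$ and with $s_j\to0$. Since $\Sigma\subset\{0\}$ for $\eps=0$, this contradicts Proposition~\ref{prop:confine}.

By Lemma~\ref{lem:continuity}, the sum over all vacua is therefore holomorphic on $\check Z$, and it equals its Laurent series everywhere. Theorem~\ref{thm:main}, with $\Omega$ large, identifies the coefficients.
\end{proof}

\subsection{Hyperquot schemes}
\begin{proof}[Proof of Corollary~\ref{cor:HQ}]
The Hyperquot scheme, with its obstruction theory, is the quasimap space for $G=\prod_jGL_{r_j}$ and $V=\bigoplus_j\Hom(\BC^{r_j},\BC^{r_{j+1}})$; see \cite{CKM,OSX}. A vector is semistable when all of its maps are injective. The functions $\ell_\rho$ are $z_{i,j}-z_{b,j+1}$ or $1-w_{i,j}/w_{b,j+1}$. Substituting them into \eqref{eq:B}, \eqref{eq:BK} and \eqref{eq:simple} gives the stated equations and factors. For (i) we also use $P_{i,j}=(1-q_j/B_{i,j})\prod_b(z_{i,j}-z_{b,j+1})$.

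The points of $\Sigma$ are the flags of subsets of the equivariant parameters, and they lie off the walls. At each of them, the weights with $\ell_\rho=0$ form a basis of the weight lattice. In the dual basis, the Bethe equations say that each of these $\ell_\rho$, multiplied by a unit, is a nonconstant monomial in $q_1,\dots,q_k$. By the implicit function theorem there is exactly one nearby solution. It is simple, and it is a power series in $q$. The result now follows from Theorems~\ref{thm:main} and~\ref{thm:K}.
\end{proof}

\subsection{A vacuum on a wall}
\begin{proof}[Proof of Proposition~\ref{prop:kronecker}]
The quotient $X=V\git G$ is a smooth Fano sixfold with even Betti numbers $1,1,3,3,3,1,1$ and no odd cohomology \cite{Dr}. In genus one, the virtual dimension of $Q_d$ is $\theta(d)$, which vanishes only for $d=0$. The space $Q_0$ is $X$, with obstruction bundle $T_X$. So the left side of the formula is the Euler number $13$. The right side counts vacua with multiplicity.

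The character $\theta$ is divisible by $3$. Hence multiplication of $x$ by a cube root of unity permutes the vacua for a fixed $q$ and preserves multiplicities. If $\alpha$ is a root of $GL_2$, then $\alpha^2$ is a $W$-invariant polynomial of degree two that does not vanish off the walls. So this action is free on the vacua off the walls. Their total multiplicity is divisible by $3$ and cannot equal $13$.
\end{proof}

\begin{remark}
The formula can be checked by hand on a quotient with a nonabelian stabilizer. Let $G=GL_2$, $V=\Sym^3\BC^2\otimes\det^{-1}$ and $\theta=\det V$, with $\eps=0$, $\Phi=0$ and no twist. The quotient stack is $BS_3$. The weights are $2x_1-x_2,\ x_1,\ x_2,\ 2x_2-x_1$. For each $q$ there is one vacuum with $x_2=-x_1$, and there are two with $8(x_1^2+x_2^2)=11x_1x_2$. At these points the factor
\[
J=\frac{4(x_1^2+x_2^2-7x_1x_2)}{(x_1-x_2)^2}
\]
takes the values $9,36,36$. So Corollary~\ref{cor:fano} gives $\deg Q_0=9^{g-1}+2\cdot36^{g-1}$. This is the Frobenius--Mednykh formula for $|\Hom(\pi_1(C),S_3)|/6$.
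\end{remark}

\end{document}
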